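\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\EDP}{\textsf{EDP}}
\newcommand{\NDP}{\textsf{NDP}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\fl}{\operatorname{fill}}
\newcommand{\N}{\mathcal N}
\newcommand{\Os}{\mathcal O}
\newcommand{\tO}{\tilde O}

\title{An $O(n^{1/4+\epsilon})$-Approximation for Edge-Disjoint Paths\\ in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Edge-Disjoint Paths (\EDP) problem asks to connect as many as possible of a given collection of vertex pairs by paths, no two of which share an edge. An $O(\sqrt n)$-approximation has been known for twenty years. It matches the integrality gap of the flow relaxation and is the best published bound even for planar graphs. Chuzhoy, Kim and Li obtained an $\tO(n^{9/19})$-approximation for the node-disjoint problem in planar graphs, and asked whether $O(\sqrt n)$ can also be improved for planar \EDP, where paths may cross. We give a randomized $O(n^{1/4+\epsilon})$-approximation for \EDP\ in all planar graphs, for every constant $\epsilon>0$, with no congestion and no assumption on degrees or connectivity. Up to the factor $n^{\epsilon}$, this matches the published bound for wall graphs. The main idea is a linear program that measures how much crossing the graph can support. When its value is large, we build a nearly proportionate crossbar. When it is small, an optimal solution contains many paths that do not meet at all, and we find a comparable routing by topological means.
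\end{abstract}

\section{Introduction}

An instance of the Edge-Disjoint Paths (\EDP) problem is an undirected graph with $n$ vertices, together with a collection of vertex pairs called \emph{demand pairs}. A path \emph{routes} a pair if it connects its two vertices. We wish to route as many pairs as possible by paths that share no edges, and we denote this maximum by $\opt$. In the Node-Disjoint Paths (\NDP) problem, the paths may not share vertices either.

Chekuri, Khanna and Shepherd~\cite{CKS06} gave an $O(\sqrt n)$-approximation for \EDP. The multicommodity flow relaxation cannot do better, since its integrality gap is $\Omega(\sqrt n)$ already on walls~\cite{GVY97}. Chuzhoy and Kim~\cite{CK15} got around this gap for \NDP\ in grids and \EDP\ in walls, with ratio $\tO(n^{1/4})$. Chuzhoy, Kim and Li~\cite{CKL16} then obtained ratio $\tO(n^{9/19})$ for \NDP\ in all planar graphs, and showed how to route $\tilde\Omega(\opt^{1/19})$ pairs there. They left open the corresponding question for \EDP. Later papers~\cite{FMS18,STV23} also list $O(\sqrt n)$ as the best ratio known for planar \EDP.

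The two problems differ in an essential way. Node-disjoint paths in a plane graph never cross, and this is the source of the upper bounds on $\opt$ in~\cite{CKL16}. Edge-disjoint paths may cross at any vertex of degree four or more. When such vertices are everywhere, as in Eulerian planar graphs, the flow relaxation is nearly tight~\cite{Kle05,KK13}. A general planar graph lies between these extremes. Its crossings may be sparse, clustered at many scales, or lined up along a face, and an algorithm has to use them about as well as the optimal solution does.

\paragraph{Other Related Work.}
Even in walls, \EDP\ has no $2^{O(\log^{1-\epsilon}n)}$-approximation unless \textsf{NP} has randomized quasi-polynomial time algorithms~\cite{CKN18}. If every edge may carry two paths, there is a constant-factor approximation in planar graphs~\cite{SS11} and a polylogarithmic one in general graphs~\cite{CL12}. Constant factors are also known when the graph remains planar after the demand pairs are added as edges~\cite{HMMSV21,GKS20}. Those algorithms round flows whose paths do not cross; such flows are studied further in~\cite{CNPS25}.

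\paragraph{Our Results and Techniques.}
We allow parallel edges and repeated pairs, and assume that their number is polynomial in $n$. All algorithms are randomized and succeed with high probability.

\begin{theorem}\label{thm:main1}
For every constant $\epsilon>0$, there is an efficient $O(n^{1/4+\epsilon})$-approximation algorithm for \EDP\ in planar graphs.
\end{theorem}

\begin{theorem}\label{thm:main2}
For every constant $\epsilon>0$, there is an efficient algorithm that routes $\Omega(\sqrt{\opt}/n^{\epsilon})$ pairs of any planar \EDP\ instance.
\end{theorem}

We outline the proof, ignoring factors $n^{O(\epsilon)}$. We first reduce to a graph of maximum degree four in which every small cut has a clearly smaller side. Distances are measured in the dual graph, and each ball is filled in with everything that it encloses. A \emph{crossing vertex} is a vertex that does not lie on the smaller side of any cut with at most three edges. Our linear program places as much weight as possible on crossing vertices, subject to one rule: a filled ball of radius $r$ receives weight at most $r^2$. Let $W$ be its value.

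The first part of the proof builds a crossbar that routes $\sqrt W$ pairs. We group the crossing vertices into nested cells, and let each cell exchange two adjacent blocks of paths in a ribbon that tours the graph. The rule of the linear program ensures that the blocks sent into a cell are narrow enough to fit there.

The second part handles small $W$. Consider the graph in which two optimal paths are adjacent if they meet at a crossing vertex. If its treewidth is $t$, the planar grid theorem gives a solution of value $\Omega(t^2)$ to the linear program. So if $W<\opt$, this graph is sparse, and about $\sqrt{\opt}$ of the optimal paths are far from interfering with each other. They form a plane multigraph on the cells, which contains a large star forest that we can find. Finally, $\opt$ can be much larger than $\sqrt n$ only because of vertices of high degree, and we show that $W$ is then about $\opt^2$.

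Both parts produce only a drawing, in which many curves run along the same edge. A single lemma converts such a drawing into a routing, by moving each curve at random within its homotopy class and then removing intersections.

Several ingredients come from earlier work. Filled balls are a form of the tangle metric of Robertson and Seymour~\cite{RS94}, and play the role of the enclosures of~\cite{CKL16}. The division into a crossbar case and a case with terminals near few faces also follows~\cite{CKL16}. Crossbars made of planar crossings appear in~\cite{Kle05,KK13}. Passing from low-congestion to disjoint routings within a homotopy class is in the spirit of Schrijver's theorem~\cite{Sch91}. Our constraint on $W$ is a discrete analogue of Frostman's condition for measures.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:setup} states the main technical theorem and splits its proof into two cases. Section~\ref{sec:tools} develops the tools that both cases use, and Sections~\ref{sec:case1} and~\ref{sec:case2} treat the cases. Section~\ref{sec:final} proves Theorems~\ref{thm:main1} and~\ref{thm:main2}.

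\section{Preliminaries}\label{sec:prelim}

Fix $0<\epsilon<1$, let $\eta=n^{\epsilon/10}$, and assume that $n$ is large. Constants may depend on $\epsilon$. The notation $\tO,\tilde\Omega$ hides factors $(\log n)^{O(1)}$, which are smaller than any fixed positive power of $\eta$. A step that succeeds with constant probability is repeated $O(\log n)$ times. For a vertex set $U$, $\delta(U)$ is the set of edges leaving $U$. A \emph{bond} is a minimal cut, or equivalently a cycle of the dual graph.

\paragraph{Expansions.}
We attach a new leaf for each end of each demand pair and let these leaves, the \emph{terminals}, replace the original ends. Let $F$ be a connected subgraph of the resulting plane graph, with at least $100$ edges. Its \emph{expansion} $G$ is obtained by replacing every vertex of degree $d\ge5$ with a $d\times d$ grid, whose top row receives the $d$ edges in order. Then $G$ is a plane graph of maximum degree four and size polynomial in $n$. Edge-disjoint paths of $F$ lift to edge-disjoint paths of $G$, by giving each path its own row of the grid. Conversely, every routing in $G$ gives one in $F$. Each edge of $F$ puts one unit of \emph{weight} on one of its ends in $G$.

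We call $G$ \emph{$\theta$-robust} if, for every set $Z$ of at most $\theta$ edges, some component of $G-Z$ has more than $3/4$ of the weight. That component is \emph{heavy} and the others are \emph{light}. We use the same words for the two sides of a cut.

\paragraph{Known Results.}
All graphs below have size polynomial in $n$.

\begin{theorem}[\cite{LR99}]\label{thm:LR}
Given $G$ and $\theta$, one can efficiently either conclude that $G$ is $\theta$-robust, or find $O(\theta\log n)$ edges whose removal leaves components with at most $4/5$ of the weight each.
\end{theorem}

\begin{theorem}[\cite{MPX13,MPVX15}]\label{thm:MPX}
For $0<\beta<1$, one can efficiently sample a partition of a graph into connected clusters with two properties. With high probability, each cluster induces a subgraph of radius $O(\log n/\beta)$. Each ball of radius $r$ meets $j$ or more clusters with probability at most $(2r\beta)^{j-1}$.
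\end{theorem}

The next result is the planar grid theorem in its tangle form. A \emph{row} of a grid minor is the union of the branch sets in one row of the grid.

\begin{theorem}[\cite{RST94}]\label{thm:RST}
There is a constant $c>0$ such that the following holds. Let $K$ be a vertex-weighted planar graph. Suppose that for every set $Z$ of at most $t$ vertices, some component $K_Z$ of $K-Z$ has more than $3/4$ of the weight. Then for every $2\le g\le ct$, $K$ has a $g\times g$ grid minor such that, whenever $|Z|<g$, every row avoiding $Z$ lies in $K_Z$.
\end{theorem}

The following is the Robertson--Seymour theorem on routing through a clique minor, applied to the line graph.

\begin{theorem}[\cite{RS95,KKR12}]\label{thm:RS}
Let $H_1,\dots,H_{3p}$ be edge-disjoint connected subgraphs of $G$, each with an edge, and every two with a common vertex. Let $Y$ be the terminals of $p$ demand pairs. If for each $i$ there are $2p$ edge-disjoint paths from $Y$ to $V(H_i)$, then all $p$ pairs can be routed efficiently.
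\end{theorem}

\begin{theorem}[\cite{HS85}; see also {\cite[\S1.2]{FM12}}]\label{thm:HS}
Take arcs in general position on a surface with boundary. Suppose that they are homotopic, with ends fixed, to disjoint simple arcs. If the arcs are not themselves simple and disjoint, then one subarc, or two subarcs with the same ends and no other common points, bound a disc.
\end{theorem}

\paragraph{Filled Balls.}
Let $G$ be $\theta$-robust and drawn on the sphere. A \emph{patch} is a set $S$ of faces that induces a connected subgraph of the dual graph. Its \emph{radius} is the radius of this subgraph. The ball $B(x,r)$, consisting of all faces within dual distance $r$ of the face $x$, is a patch. Let $E(S)$ be the set of edges with both sides in $S$. The \emph{region} of $S$ is the open set formed by the faces of $S$ and the interiors of the edges of $E(S)$. The components of its complement correspond to the components of $G-E(S)$.

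\begin{lemma}\label{lem:outer}
Let $S$ have radius $r\le\theta/8$. Exactly one component of $G-E(S)$, called \emph{outer}, lies on the heavy side of every bond $Z\subseteq E(S)$ with $|Z|\le\theta/2$. Every other component lies on the light side of such a bond with at most $2r+1$ edges.
\end{lemma}

\begin{proof}
Take a breadth-first tree of $S$. Each non-tree edge closes a \emph{fundamental} bond with at most $2r+1$ edges. The components of $G-E(S)$ are the nodes of a tree whose edges are the fundamental bonds. Direct each of these edges towards its heavy side. Any two heavy sides intersect, so there is a unique sink $O$. It is the only component on the heavy side of all fundamental bonds.

Now go around the dual cycle $Z$ one edge at a time, closing the part traversed so far with two tree paths. This gives cuts of size at most $\theta$ that lead from the empty cut to $Z$. Consecutive cuts differ by at most one fundamental bond. Light sides have less than $1/4$ of the weight, so the light side of the symmetric difference of two such cuts is the symmetric difference of their light sides. Hence $O$ is never on the light side.
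\end{proof}

Let $\fl(S)$ be the sphere minus the complementary component that contains the outer component. It is an open disc, and each edge on its boundary has exactly one side in $S$. A \emph{filled $r$-ball} is a set $\fl(B(x,r))$. From now on, all radii and all cut sizes in such statements are at most $\theta/100$.

\begin{lemma}\label{lem:fill}
The following hold.
\begin{itemize}
\item[(F1)] If $S\subseteq S'$ then $\fl(S)\subseteq\fl(S')$. Disjoint patches have nested or disjoint fills.
\item[(F2)] If a filled $r$-ball meets a filled $r'$-ball, then both lie in one filled $(r+2r')$-ball.
\item[(F3)] Each light component of $G-Z$ lies in a filled $|Z|$-ball. If $Z$ is a bond, this ball can be chosen to contain $Z$ too.
\item[(F4)] If all edges of $Z$ lie in $\fl(S)$, then the outer component of $S$ lies in the heavy component of $G-Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(F1) The outer component of $S'$ is on the heavy side of all fundamental bonds of $S$, so it lies in the outer component of $S$. Now let $S,S'$ be disjoint. Let $X$ be the complementary component of the region of $S$ that contains the region of $S'$, and define $X'$ symmetrically. Then $X\cup X'$ is the sphere, so by weight at least one of them is outer. If both are, the fills are disjoint. If only $X'$ is, then $\fl(S')\subseteq X\subseteq\fl(S)$.

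(F2) If the balls share a face, enlarge the first one. Otherwise their fills are nested.

(F3) A light component lies on the light side of a bond contained in $Z$. Apply Lemma~\ref{lem:outer} to a ball that contains the dual cycle of this bond.

(F4) Otherwise the outer component lies on the light side of a bond in $Z$. By (F3) and (F2), one filled ball then contains both this side and $\fl(S)$. It thus contains every vertex, including its own outer component, which is impossible.
\end{proof}

A single vertex is never heavy. So every vertex lies in a filled $4$-ball, and no outer component is a single vertex. It follows that every neighbor of a vertex of $\fl(B(x,r))$ lies in $\fl(B(x,r+2))$.

\section{Algorithm Setup}\label{sec:setup}

In this section and the next three, $G$ is a $\theta$-robust expansion with $\theta\ge\eta^6$. A subgraph is \emph{local} if it lies in a filled $(\theta/\eta)$-ball. A \emph{non-local routing} is a family of edge-disjoint paths that route distinct demand pairs, none of which is local. Let
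\[ f(k)=\max\{\sqrt k,\ k/n^{1/4}\}. \]
The following is our main technical result. Section~\ref{sec:final} derives the main theorems from it.

\begin{theorem}\label{thm:robust}
There is an efficient algorithm that routes at least $f(k)/\eta^7$ pairs whenever $G$ has a non-local routing of size $k\le\eta\theta$.
\end{theorem}

\subsection{The Linear Program}

A vertex is a \emph{crossing vertex} if it lies in the heavy component of $G-Z$ for every set $Z$ of at most three edges. Such a vertex has degree four. Let $L$ be the largest integer with $\eta^{L+2}\le\theta$. Then $L=O(1)$ and $\theta/\eta^2<\eta^{L+1}\le\theta/\eta$. There is a variable $w_v\ge0$ for each crossing vertex $v$:
\[
\text{(LP-cross)}\qquad \max\sum_v w_v\quad\text{s.t.}\quad
\sum_v w_v\le\eta^{2L+2},\qquad
\sum_{v\in\fl(B(x,r))}w_v\le r^2\quad\forall x,\ \forall\, 1\le r\le\theta/\eta .
\]
Let $W$ be the optimal value. The two cases of the algorithm are given by the next two theorems.

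\begin{theorem}\label{thm:case1}
There is an efficient algorithm that routes $\Omega(\min\{k,\sqrt W/\eta^3\})$ pairs whenever $G$ has a non-local routing of size $k$.
\end{theorem}

\begin{theorem}\label{thm:case2}
Let $\eta\le m\le\theta/\eta^2$. There is an efficient algorithm that routes $\tilde\Omega(\min\{m,k/m\})$ pairs whenever $G$ has a non-local routing of size $k$ in which $O(km)$ pairs of paths share a vertex.
\end{theorem}

We obtain lower bounds on $W$ from grids. Call a $g\times g$ grid minor of $G$ \emph{heavy} if, for every set $Z$ of fewer than $g/2$ edges, each row that avoids the ends of $Z$ lies in the heavy component of $G-Z$. A branch set is \emph{central} if its grid distance to the border is at least $g/10$.

\begin{lemma}\label{lem:grid}
Let $G$ have a heavy $g\times g$ grid minor, where $g\le\eta^{L+1}$ exceeds a large constant. Suppose that at least half of its central branch sets contain a vertex within distance two of a crossing vertex. Then $W=\Omega(g^2)$.
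\end{lemma}

\begin{proof}
We first show that, for $1\le r\le g/100$, a filled ball $D=\fl(B(x,r))$ meets $O(r^2)$ central branch sets. Suppose that it meets two of them whose coordinates differ by more than $4r+2$ in some direction. Consider the squares of radii $2r+1,\dots,4r+1$ around the first. They give $2r+1$ disjoint nested cycles of $G$ that separate the two branch sets on the sphere, and the connected set $D$ meets each of them.

Each of these cycles has an edge in $E(B(x,r))$. Otherwise it lies in a non-outer component, and so on the light side of a bond with at most $2r+1$ edges. But the cycle meets at least $4r+3$ rows, one of which avoids the ends of that bond, contradicting heaviness. So $B(x,r)$ has a face inside all the cycles and a face outside all of them. These faces are at distance at least $2r+1$, which is impossible.

For each branch set as in the statement, add a small constant $c'$ to $w_v$, for a crossing vertex $v$ within distance two of it. If $v\in\fl(B(x,r))$, then the branch set meets $\fl(B(x,r+4))$. So the constraints with $r\le g/200$ hold. The other constraints hold because the total is at most $c'g^2$.
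\end{proof}

\subsection{Proof of Theorem~\ref{thm:robust}}

We run the algorithm of Theorem~\ref{thm:case1}, and that of Theorem~\ref{thm:case2} for every power of two $m$ in its range. We also try to route a single pair, and we return the best solution. Let $\Os$ be a non-local routing of size $k\le\eta\theta$.

\paragraph{Large routings: $k\ge\eta^4\sqrt n$.}
Deleting $\theta/4$ vertices removes at most $\theta$ edges. So Theorem~\ref{thm:RST} gives a heavy grid minor with $g=\lfloor\eta^{L+1}\rfloor=\Omega(k/\eta^3)=\Omega(\eta\sqrt n)$.

Consider the $d\times d$ grid $Q$ that replaced a vertex of high degree. Its interior vertices are pairwise $4$-edge-connected, so either all or none of them are crossing vertices. If all are, every vertex of $Q$ is within distance two of a crossing vertex. If none is, some set $Z$ of at most three edges puts all but seven vertices of $Q$ into one light component. A branch set that meets this component has an end of $Z$ in its row. It also has one in its column, since the column meets a row in the heavy component. So $Q$ meets $O(1)$ branch sets.

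Every central branch set contains a non-terminal vertex. Therefore all but $O(n)=o(g^2)$ of them satisfy the condition of Lemma~\ref{lem:grid}. Thus $W=\Omega(k^2/\eta^6)$, and Theorem~\ref{thm:case1} routes $\Omega(k/\eta^6)$ pairs, which suffices.

\paragraph{Small routings: $k<\eta^4\sqrt n$.}
Here $f(k)\le\eta^2\sqrt k$, so it suffices to route $\sqrt k/\eta^5$ pairs. We may assume that $k>\eta^{10}$. Note that $\sqrt k\le\theta/\eta^2$.

Suppose that two paths of $\Os$ meet at a vertex $v$ that is not a crossing vertex. Then $v$ lies in a light component $U$ with $|\delta(U)|\le3$. Both paths leave $U$, since $U$ is local by (F3). So one of them uses exactly one edge of $\delta(U)$, and $U$ contains its entire segment from some terminal to $v$. Charge the pair of paths to this terminal. For a fixed terminal, take the charged vertex farthest from it along its path. The corresponding set $U$ contains all its charged vertices and meets at most two other paths. So there are at most $4k$ charged pairs. By Tur\'an's theorem, there is $\Os'\subseteq\Os$ with $|\Os'|\ge k/9$ whose paths meet only at crossing vertices.

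Let $J$ be the intersection graph of $\Os'$. If $J$ has at most $|\Os'|\sqrt k$ edges, then Theorem~\ref{thm:case2} with $m=\Theta(\sqrt k)$ routes $\tilde\Omega(\sqrt k)$ pairs.

Otherwise $J$ has treewidth at least $\sqrt k$. By the usual relation between treewidth and balanced separators~\cite{RS86}, there is $X\subseteq\Os'$ such that deleting any $\sqrt k/10$ vertices of $J$ leaves a component with more than $3/4$ of $X$. Let $K$ be the union of the paths of $\Os'$. Give weight one to one terminal of each path in $X$, and weight zero to all other vertices of $K$. Every vertex lies on at most two paths. So Theorem~\ref{thm:RST} applies to $K$ with $t=\sqrt k/20$, and each component $K_Z$ contains an entire path of $\Os'$.

We obtain a grid minor with $g=\Theta(\sqrt k)$ and $g\le\eta^{L+1}$. It is heavy in $G$. Indeed, let $Z$ be the ends of fewer than $g/2$ edges. After these edges are deleted from $G$, the component containing $K_Z$ contains a non-local path, so it is heavy by (F3). Every central branch set contains a vertex of degree at least three in $K$. Two paths meet there, so it is a crossing vertex. By Lemma~\ref{lem:grid}, $W=\Omega(k)$, and Theorem~\ref{thm:case1} routes $\Omega(\sqrt k/\eta^3)$ pairs. \qed

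\section{Networks, Lanes, and Drawings}\label{sec:tools}

\subsection{Constructing Networks}

A \emph{$\sigma$-partition} is a partition of the faces into patches of radius $\tO(\sigma)$, such that every ball of radius $\sigma$ meets $O(\log n)$ patches. Theorem~\ref{thm:MPX}, applied to the dual graph, gives one.

A $\sigma$-partition can be coarsened into a $\sigma'$-partition for any $\sigma'\ge\sigma$. Contract its patches in the dual graph. Each ball of radius $\sigma'$ is mapped into a ball of radius $h=O((\sigma'/\sigma)\log n)$. Apply Theorem~\ref{thm:MPX} to the contracted graph with $\beta=1/(2h\log^2n)$. Each fixed ball of radius $\sigma'$ then lies in a single new patch with probability at least $1-1/\log^2 n$. We coarsen only $O(1)$ times, so the hidden factors remain polylogarithmic.

To build a \emph{network at scale $\sigma$}, where $\eta\le\sigma\le\theta/\eta$, take a $\sigma$-partition, called \emph{fine}. Let $\rho=\tO(\sigma)$ be ten times the sum of $\sigma$ and the bound on the radii of its patches. Coarsen it into a $3\rho$-partition, called \emph{coarse}, whose patches have radius at most $R=\tO(\sigma)$.

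By (F1), the maximal fills of coarse patches are disjoint open discs. We call them \emph{cells}. Their complement is a connected subgraph $\N$ of $G$, the \emph{network}, whose faces are the cells. The two sides of every edge of $\N$ lie in different coarse patches, and hence in different fine patches. A vertex $v$ is \emph{deep} if no filled $\rho$-ball contains both $v$ and an edge of $\N$. We write $\Delta_x=\fl(B(x,\rho/2))$.

\begin{lemma}\label{lem:net}
\begin{itemize}
\item[(N1)] The faces of any ball of radius $\rho$ lie in $O(\log n)$ cells.
\item[(N2)] Each vertex is deep with probability at least $1-1/\log^2n$.
\item[(N3)] For each face $x$ there are $O(\log^2n)$ edges in $\Delta_x$, called \emph{gates}, such that every walk in $\N$ that meets $\fl(B(x,\sigma))$ and uses no gate stays in $\Delta_x$.
\end{itemize}
\end{lemma}

\begin{proof}
(N1) holds by construction.

For (N2), let $\fl(B(x,\rho))$ be maximal under inclusion among the filled $\rho$-balls containing $v$. Any other such ball either shares a face with $B(x,\rho)$ or, by (F1) and maximality, has its fill inside $\fl(B(x,\rho))$. So all of them lie in $\fl(B(x,3\rho))$. If $B(x,3\rho)$ lies in one coarse patch, its fill lies in a cell, and $v$ is deep.

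For (N3), let $S,S'$ be adjacent fine patches that meet $B(x,\sigma)$. There are $O(\log^2n)$ such pairs, and $\fl(S\cup S')$ lies in $\Delta_x$ together with its boundary. An edge of $\N$ that lies in $\fl(S\cup S')$ and has an end outside it runs between $S$ and $S'$ and touches the outer component. There are at most two such edges. To see this, contract $S$ and $S'$ in the dual graph. The edges between them become parallel edges, and the outer component lies in one of the faces that these bound. Declare these edges to be gates.

A walk in $\N$ can leave $\fl(B(x,\sigma))$ only along an edge between two such patches $S,S'$. Unless it uses a gate, it then remains in $\fl(S\cup S')$.
\end{proof}

We also use \emph{hierarchies} $\N_1\supseteq\dots\supseteq\N_L$ of networks at scales $\sigma_j=\eta^j$, with parameters $\rho_j$. Here the fine partition of level $j+1$ is a coarsening of the coarse partition of level $j$, so the cells are nested. A single network at any scale also counts as a hierarchy, with one level. The whole sphere is regarded as the only cell above the top level.

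\subsection{Drawing Lanes}

Thicken $G$ slightly, so that many disjoint curves can run along one edge. Shrink every cell a little, and cells of lower levels more than those of higher levels. A curve inside a cell of level $j+1$ and outside all cells of level $j$ then follows a walk in $\N_j$.

\begin{lemma}\label{lem:lanes}
Let $A$ be a cell of level $j+1$, and let $\mathcal A$ be a set of cells of level $j$ inside it. We can order $\mathcal A$ so that the following holds, both for this order and for its reverse. Given an integer $b$ and an interval $I(A')\subseteq\{1,\dots,b\}$ for each $A'\in\mathcal A$, we can draw $b$ disjoint simple curves in $A$, called \emph{lanes} and numbered from left to right, such that:
\begin{itemize}
\item lane $i$ passes once through each $A'$ with $i\in I(A')$, in the given order, and meets no other cell of level $j$;
\item the lanes of $I(A')$ enter and leave $A'$ side by side; and
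\item each lane follows each edge $O(1)$ times.
\end{itemize}
Unless $A$ is the sphere, the lanes start and end side by side at any prescribed place on its boundary.
\end{lemma}

\begin{proof}
The part of $\N_j$ in the closure of $A$ is connected, because $\N_j$ and the boundary of $A$ are connected. Take a spanning tree of this part, as seen from inside $A$. Attach each cell of $\mathcal A$, and the prescribed place, to the tree by a short arc. Walking around the tree gives a simple curve that dips once into each cell of $\mathcal A$ and turns back. Take $b$ parallel copies of it. At a cell $A'$, let the copies on the inner side of $I(A')$ turn back before reaching $A'$. Let those on the outer side go around $A'$, along its boundary.
\end{proof}

\subsection{From Drawings to Routings}

Fix a hierarchy and a set of vertices, called \emph{holes}, that are deep at every level. Remove a small disc around each hole. A \emph{drawing} is a family of disjoint simple arcs, called \emph{strands}, that run along the thickened graph and have their ends on the boundaries of these discs. Each strand follows a walk of $G$, which visits holes only at its ends. The \emph{load} of an edge is the total number of times that strands traverse it.

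We consider drawings in which each walk consists of a \emph{tail} at each end and, between them, $O(1)$ \emph{portions}. A portion of level $j$ is a walk in $\N_j$ that uses each edge $O(1)$ times. Each of its ends is assigned to a cell of level $j$ or $j+1$ that contains a hole, and lies on the boundary of that cell.

\begin{lemma}\label{lem:spread}
Suppose that the portions of level $j$ traverse each edge at most $\ell_j$ times, and that at most $\ell_j$ of their ends are assigned to each cell. Then we can efficiently find a homotopic drawing in which the load of each edge $e$ exceeds the load due to the original tails by at most
\[ O(\log^3n)+\tO\Big(\sum_j\ell_j/\sigma_j\Big). \]
There is no excess unless, for some $j$, a filled $(\rho_j/2)$-ball contains both $e$ and an edge of $\N_j$.
\end{lemma}

\begin{proof}
\emph{Spreading.} We treat the strands independently. For each level $j$ in turn, use Theorem~\ref{thm:MPX} to partition the faces into patches of radius at most $\sigma_j/3$. Let $\N'_j$ be the complement of their fills. Each edge belongs to $\N_j'$ with probability $O(\log n/\sigma_j)$.

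Consider a maximal subwalk that lies inside a face $D$ of $\N'_j$ and contains a remaining point of an original portion of level $j$. Replace it by a walk along the boundary of $D$ with the same ends. For every face $x$ of $G$ incident to a boundary edge of $D$, the closure of $D$ lies in $\fl(B(x,\sigma_j))$. The disc $\Delta_x$ of level $j$ then contains an edge of $\N_j$, so it contains no hole. The replacement is therefore a homotopy. After all levels are processed, repeatedly erase null-homotopic closed subwalks. The resulting walk lifts to a simple path in the universal cover of the sphere minus the holes.

\emph{Loads.} Fix an edge $e$, a face $x$ incident to it, and a level $j$. Cut the original portions of level $j$ into \emph{pieces}: single traversals of gates of $x$, and maximal subwalks without gates. A piece is \emph{near} if it meets $\fl(B(x,\sigma_j))$. By (N3), near pieces lie in $\Delta_x$. If there is a near piece, $\Delta_x$ contains no hole, so its lifts to the universal cover are disjoint discs.

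Take a traversal of $e$ in the new walk that does not come from a tail. Then, for some $j$, we have $e\in\N'_j$, and the lift of this traversal lies in the same lift of $\Delta_x$ as a near piece of the strand. That disc contains one lift of $e$, which is traversed at most once. So the strand makes at most $\sum_j\mathbf 1[e\in\N'_j]\,p_j$ such traversals, where $p_j$ is its number of near pieces of level $j$. This also proves the last sentence of the lemma.

Each strand has $p_j=O(\log^2n)$. We claim that all strands together have $O(\ell_j\log^2n)$ near pieces. Every near piece is a gate traversal, follows one, or begins a portion at a point of $\Delta_x$. Only the third kind needs an argument. The cell to which such a point is assigned meets $\Delta_x$. It contains a hole, so it is not contained in $\Delta_x$. Hence it contains a point of the boundary of $\Delta_x$, and with it a face of $B(x,\rho_j/2)$. By (N1) there are $O(\log n)$ such cells, which proves the claim.

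The excess load of $e$ is thus bounded by a sum of independent variables of size $O(\log^2n)$, with expectation $\tO(\sum_j\ell_j/\sigma_j)$. A Chernoff bound gives the stated estimate.

\emph{Uncrossing.} Draw the new walks in general position, with intersections only near vertices. As long as there is an intersection, Theorem~\ref{thm:HS} gives a null-homotopic loop or two homotopic subarcs. We can find one by trying all pairs of intersection points. Delete the loop, or exchange the two subarcs and pull their ends apart. This preserves all homotopy classes, increases no load, and reduces the number of intersections. After polynomially many steps we have a drawing.
\end{proof}

\section{Case 1: Many Crossing Vertices}\label{sec:case1}

In this section we prove Theorem~\ref{thm:case1}. If $W<\eta^6$, one pair suffices, so assume that $W\ge\eta^6$. We use the following crossbar.

\begin{theorem}\label{thm:crossbar}
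We can efficiently find edge-disjoint connected subgraphs $H_1,\dots,H_s$, each with an edge, where $\sqrt W/\eta^3\le s\le\theta/\eta$, such that:
\begin{itemize}
\item every two of them share a vertex; and
\item if $|Z|\le s/4$, every $H_i$ with no edge in $Z$ lies in the heavy component of $G-Z$.
\end{itemize}
\end{theorem}

We first show that this implies Theorem~\ref{thm:case1}. For a set $Y$ of at most $s/2$ terminals, let $r(Y)$ be the minimum of $|\delta(U)|$ over sets $U\supseteq Y$ with less than $1/4$ of the weight. Then $r(Y)\le|Y|$. Take minimizers for two sets. Their union has a boundary of at most $\theta$ edges and less than half of the weight, so it again has less than $1/4$. Hence $r$ is submodular on this range. Call $Y$ \emph{free} if $|Y|\le s/4$ and $r(Y)=|Y|$. The free sets are the independent sets of a matroid.

By Menger's theorem and Theorem~\ref{thm:crossbar}, a set $Y$ of size at most $s/4$ is free if and only if, for every $i$, there are $|Y|$ edge-disjoint paths from $Y$ to $V(H_i)$. So freeness can be tested.

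Let $p=\min\{k,\lfloor s/8\rfloor\}$. The terminals of any $p$ paths of a non-local routing form a free set. Indeed, by (F3) each of these paths must leave any set $U$ as above with $|\delta(U)|<2p$, and so it uses two edges of $\delta(U)$. We add demand pairs greedily, while their terminals form a free set and there are at most $p$ of them. As long as fewer than $p/2$ pairs are chosen, the exchange property lets us add more than $p$ of those $2p$ terminals, and hence a whole pair. We end with at least $p/2$ pairs, and Theorem~\ref{thm:RS} routes them.

The rest of the section proves Theorem~\ref{thm:crossbar}.

\subsection*{Step 1: Choosing the Crossing Vertices}

Take an optimal solution to (LP-cross). Every $w_v$ is at most $16$. Sample each $v$ independently with probability $w_v/\eta^4$. With high probability, the sample has size between $W/(2\eta^4)$ and $2\eta^{2L-2}$, and
\begin{equation}\label{eq:sample}
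\text{every filled $r$-ball with $r\le\theta/\eta$ contains $O((1+r^2/\eta^4)\log n)$ sampled vertices.}
\end{equation}
Build a hierarchy with $L$ levels. By (N2), we may assume that half of the sample is deep at every level, and we discard the rest. By~\eqref{eq:sample}, a cell of level $1$ contains $\tO(1)$ sampled vertices. We keep one in each such cell that has any.

The cells containing these vertices form a tree, rooted at the sphere. We make it regular from the bottom up. For $j=2,\dots,L+1$, discard children so that each cell of level $j$ has a number of children that is a power of four. Then keep only the cells with the value $q_j^2$ that preserves the most vertices. Each level loses a factor $O(\log n)$. The remaining vertices are the holes.

Let $s_1=1$, $s_j=q_js_{j-1}$, and $s=s_{L+1}$. Each remaining cell of level $j$ contains exactly $s_j^2$ holes. By~\eqref{eq:sample} and the bounds on the size of the sample,
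\begin{equation}\label{eq:sizes}
s=\tilde\Omega(\sqrt W/\eta^2),\qquad s_{j+1}=\tO(\eta^{j-1})\quad\text{for }1\le j\le L .
\end{equation}
In particular, $s\ge\sqrt W/\eta^3$ and $\sqrt\eta\le s\le\theta/\eta$.

\subsection*{Step 2: the Drawing}

We draw $2s$ lanes recursively. A cell of level $j$ receives $2s_j$ adjacent lanes. It must exchange the left half with the right half, so that each left lane crosses each right lane exactly once, at a hole. At level $1$, the two lanes cross at the hole of the cell.

At level $j+1$, divide each half into $q_{j+1}$ blocks of $s_j$ lanes. The halves can be exchanged by $q_{j+1}^2$ transpositions of adjacent blocks, one for each pair of a left block and a right block. Apply Lemma~\ref{lem:lanes} to the children, giving the $i$th child the interval of positions involved in the $i$th transposition. Then continue inside the children.

At the root we obtain curves $a_1,\dots,a_s$ and $b_1,\dots,b_s$, where $a_i$ crosses $b_{i'}$ at a hole $v_{ii'}$ and there are no other intersections. A \emph{link} is the part of one of these curves between two consecutive holes. Different links meet only at holes.

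Let $\lambda$ be an odd integer with $\lambda=\Theta(\log^4n)$. Replace each lane by $\lambda$ parallel copies, so that each link becomes $\lambda$ parallel strands. It remains to say how the strands run inside cells of level $1$. Call an edge \emph{inner} if it lies in a filled $4\lambda$-ball that contains a hole. Since holes are deep, such an edge lies in the same cell of level $1$ as that hole.

\begin{lemma}\label{lem:tails}
Let $v$ be a hole and $A$ its cell of level $1$. There are $4\lambda$ paths from $v$ to the boundary of $A$, inside $A$, that use each inner edge at most $\lambda$ times and each other edge at most once.
\end{lemma}

\begin{proof}
Use these bounds as capacities. If the flow does not exist, some bond $Z$ inside $A$, of capacity less than $4\lambda$, separates $v$ from the outer component. Then $|Z|<4\lambda$. By (F4), $v$ is on the light side of $Z$. By (F3), all edges of $Z$ are inner. Since $v$ is a crossing vertex, $|Z|\ge4$, so the capacity is at least $4\lambda$, a contradiction.
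\end{proof}

Take this flow to be acyclic. Pair its incoming and outgoing units at each vertex without crossings. This gives $4\lambda$ disjoint curves, exactly $\lambda$ of which start along each edge at $v$. They are the tails. Four groups of $\lambda$ strands arrive at the boundary of $A$. Connect them to the four groups of tails in the same cyclic order, with each strand going around the boundary at most twice. Finally, discard the parts of the lanes before their first hole and after their last hole.

Each strand has $O(1)$ portions. By~\eqref{eq:sizes}, Lemma~\ref{lem:spread} applies with $\ell_j=O(\lambda s_{j+1})=\tO(\eta^{j-1})$, so $\sum_j\ell_j/\sigma_j=\tO(1/\eta)$. An inner edge gets no excess load: otherwise, by (F2), a filled $\rho_j$-ball would contain both a hole and an edge of $\N_j$. Every other edge gets load at most $1+O(\log^3n)$. We obtain a drawing in which \emph{every edge has load at most $\lambda$}.

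\subsection*{Step 3: Removing the Congestion}

Two consecutive strands of a link, together with short arcs on the two holes, form a null-homotopic simple closed curve. This curve bounds a disc that contains no hole, and therefore no other strand. So the strands of each link form a band, and the bands of different links are disjoint.

Keep only the middle strand of each link. Suppose that two middle strands use the same edge. A segment drawn across this edge from one to the other must leave the first band and enter the second. It therefore crosses $(\lambda-1)/2$ further strands of each, and the load is at least $\lambda+1$. Hence the middle strands are edge-disjoint.

Let $H_i$ be the union of the middle strands of the links of $a_i$ and of $b_i$. These subgraphs are connected and edge-disjoint, and $v_{ii'}$ lies in both $H_i$ and $H_{i'}$.

Let $|Z|\le s/4$. At least $3s/4$ of the $H_i$ have no edge in $Z$, and all of these lie in one component of $G-Z$. That component contains at least $s^2/2$ holes. If it were light, it would lie in a filled $(s/4)$-ball by (F3). This contradicts~\eqref{eq:sample}, since $s\ge\sqrt\eta$. Theorem~\ref{thm:crossbar} follows. \qed

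\section{Case 2: Few Intersecting Pairs}\label{sec:case2}

In this section we prove Theorem~\ref{thm:case2}. Build a single network at scale $\sigma=m$. Its coarse patches have radius at most $R=\tO(m)\le\theta/\eta$, so anything inside a cell is local. Discard all pairs with a terminal that is not deep. By (N2), we may assume that at least $k/2$ paths of the given routing remain.

\subsection*{Step 1: Windows}

Let $A=\fl(S)$ be a cell. Take a breadth-first tree of $S$ of depth at most $R$, and a point in its root face, called the \emph{center} of $A$. For each edge on the boundary walk of $A$, draw a \emph{spoke} from the center along the tree to the midpoint of that edge. We draw the spokes disjoint except at the center. Each of them crosses at most $R$ edges.

The spokes cut $A$ into \emph{wedges}. Each wedge touches the boundary of $A$ in one vertex and two half-edges. A \emph{window} is a union of consecutive wedges together with the spokes between them; the whole cell is also a window. A terminal \emph{escapes} through a window if some path connects it to the boundary of $A$ and lies in the window except for its last vertex.

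\begin{lemma}\label{lem:windows}
There are $q=\tilde\Omega(k/m)$ demand pairs, and a window for each of their terminals through which it escapes, such that:
\begin{itemize}
\item windows of different pairs are disjoint, and the two windows of one pair are equal or disjoint; and
\item the pairs with two disjoint windows can be drawn as the edges of a plane multigraph on the centers, with the cyclic order at each center given by the windows.
\end{itemize}
\end{lemma}

\begin{proof}
Say that two paths of the routing \emph{conflict} if they share a vertex, or if one of them meets the closure of a wedge that contains a terminal of the other. A non-local path that meets a wedge also meets its boundary, and at most $2R+2$ paths do so. Hence there are $O(k(m+R))$ conflicts. Tur\'an's theorem gives $\tilde\Omega(k/m)$ paths without conflicts.

Give each terminal of these paths the maximal window that contains it and no terminal of another chosen path. The terminal escapes through this window along its own path. The two windows of one path are equal or disjoint. Each window overlaps at most two windows of other paths, so we can keep one fifth of the paths and make the windows of different paths disjoint.

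For a path with two disjoint windows, extend each end to the center through the wedge of its terminal, and take a simple arc in the resulting curve. Since there are no conflicts, arcs of different paths meet only at centers.
\end{proof}

\subsection*{Step 2: Selecting and Drawing the Pairs}

We run the following two procedures, and keep the one that selects more pairs. Each selects at most $m$ pairs and draws them, with their terminals as the holes and their escape paths as the tails.

\paragraph{Pairs inside one cell.}
Suppose that half of the pairs of Lemma~\ref{lem:windows} have both terminals in the same cell. Within each cell, their pairs of windows do not interleave, because two loops at a vertex of a plane graph do not.

In each cell, we compute a largest family of pairs and escape windows that satisfies the first condition of the lemma and does not interleave. This is a maximum non-crossing family of pairs of intervals on a circle. It is found by the usual dynamic program over intervals, after trying every place to cut the circle. We obtain at least $q/2$ pairs in total, and keep at most $m$.

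Join the two escape paths of each pair by a curve that runs just outside the shrunk cell. These curves can be drawn disjointly. If the two escape paths meet, use a path in their union instead; this strand consists only of tails.

\paragraph{Pairs between different cells.}
Now suppose that half of the pairs join different cells. A \emph{job of size $y$} consists of a cell $A$, a window $I$ of $A$, another cell $A'$, and $y$ demand pairs between $A$ and $A'$ with pairwise disjoint escape windows. We require that the windows in $A$ lie in $I$, and that the pairs occur in clockwise order around $A$ and in counter-clockwise order around $A'$. Given $A$, $I$, $A'$ and $y$, we can test for such a job by trying every first pair and computing a longest chain.

The simple graph underlying our plane multigraph is a union of three forests, and so of six star forests. Choose the star forest with the most edges, counted with multiplicity. Losing a factor $O(\log n)$, keep only the leaves whose multiplicity lies in $[y',2y')$, for one value $y'$.

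Consider a star with $b$ leaves, and list the leaves at the other ends of its edges in cyclic order around the center. By planarity, no two leaves alternate as $u,u',u,u'$. So the list has at most $2b$ maximal runs of equal entries, and at least $b/2$ leaves have at most four runs each. Each of these leaves has a run of length at least $y=\lceil y'/4\rceil$. Parallel edges occur in opposite cyclic orders at their two ends, so this run gives a job of size $y$. We obtain $\tilde\Omega(q/y)$ jobs with distinct cells $A'$ and disjoint windows $I$, in which no cell plays both roles.

The algorithm colors the cells red and blue at random, and considers only jobs with $A$ red and $A'$ blue. A quarter of the above jobs survive in expectation. For each value of $y$, it picks jobs greedily. A job is \emph{available} if its cell $A'$ is unused and its window $I$ is disjoint from those already picked. At each step we pick an available job with $I$ minimal under inclusion.

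A pick makes at most three of the surviving jobs unavailable. One may use the same $A'$. Any other has a window that meets $I$ without being properly inside it, and so contains one of the two end wedges of $I$. For the best $y$ we thus select $\tilde\Omega(q)$ pairs, and we keep at most $m$.

Apply Lemma~\ref{lem:lanes} to the cells that are used. For one of its two orders, at least half of the pairs have their red cell before their blue cell. Keep these pairs and give each one a lane. Number the lanes so that those of each red cell are consecutive and in clockwise order, and those of each job are consecutive. Each cell then has an interval of lanes.

Keep only the part of each lane from its red cell to its blue cell. Read from left to right, the lanes leave a red cell in clockwise order and reach a blue cell in counter-clockwise order. These are the cyclic orders of their escape paths. So we can connect the lanes to the escape paths without intersections, going at most twice around each cell.

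\subsection*{Step 3: Removing the Congestion}

We now have a drawing of $\tilde\Omega(\min\{m,k/m\})$ pairs. The tails are edge-disjoint, and Lemma~\ref{lem:spread} applies with $\ell_1=O(m)$ and $\sigma_1=m$. It gives a drawing in which every edge has load at most some $c=\tO(1)$, where we may take $c\ge2$.

We finish with the sampling argument of Clarkson and Shor~\cite{CS89}. Keep each of the $b$ strands independently with probability $1/c$. Join two kept strands if they are the only kept strands on some edge, drawing the connection across that edge. After each strand is contracted, this is a planar graph, so its expected number of edges is at most $3b/c$. Two strands that share an edge are joined with probability $\Omega(1/c^2)$. Therefore only $O(cb)$ pairs of strands share an edge. The greedy algorithm finds $\Omega(b/c)$ pairwise edge-disjoint strands, and each contains a path that routes its pair. This proves Theorem~\ref{thm:case2}. \qed

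\section{Proof of Theorems~\ref{thm:main1} and~\ref{thm:main2}}\label{sec:final}

Both theorems follow from the next one. Apply it to the whole graph, with $\kappa$ equal to the number of demand pairs, and note that $f(k)\ge\sqrt k$ and $k/f(k)\le n^{1/4}$.

\begin{theorem}\label{thm:reduction}
There is an efficient algorithm that, given a subgraph $F$ and a number $\kappa\le n^{O(1)}$, routes $\tilde\Omega(f(k)/\eta^7)$ pairs whenever $F$ has a routing $\Os$ of size $k\le\kappa$.
\end{theorem}

\begin{proof}
We use recursion on $\kappa$. It drops by a factor $\sqrt\eta$ in each call, so the recursion has constant depth. If $\kappa\le\eta^7$, we route one pair. Otherwise let $\theta=\kappa/\eta$.

We decompose $F$ into a forest of \emph{parts}, whose roots are the components of $F$. A part with fewer than $100$ edges is a leaf. For any other part, let $G$ be its expansion and apply Theorem~\ref{thm:LR}.

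If it returns a set $Z$ of edges, we delete $Z$ from $G$.

Otherwise $G$ is $\theta$-robust. We build a network at scale $\theta/\eta$ and delete its vertices. If no cell has more than $3/4$ of the weight, let $Z=\emptyset$. If one does, cut it into wedges as in Section~\ref{sec:case2}. The vertices of a wedge are separated from the rest of $G$ by $O(R)$ edges of the cell. By (F4) they have less than $1/4$ of the weight. So some window has between $1/4$ and $1/2$ of the total weight. Let $Z$ be the edges crossing its two bounding spokes, and delete them as well.

In both cases $|Z|\le\kappa/\sqrt\eta$, and each remaining component has at most $4/5$ of the weight. The children of the part are the sets of its edges that lie within these components. The forest has depth $O(\log n)$, and the parts at any one depth are edge-disjoint.

Follow each path of $\Os$ down the forest. In each part, fix edge-disjoint lifts of the paths to $G$ before the network is sampled. A path stops at the first part in which one of the following happens:
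\begin{itemize}
\item[(a)] $G$ was declared robust and the path is not local;
\item[(b)] the path uses an edge of $Z$;
\item[(c)] the part is a leaf; or
\item[(d)] the path is local but meets the network.
\end{itemize}
If none of these happens, the path lies in a child. A local path with a deep terminal does not meet the network. So by (N2), a path stops for reason (d) with probability $O(1/\log n)$. We may assume that this happens to at most half of the paths. Hence there are a depth and a reason among (a)--(c) that account for $\Omega(k/\log n)$ paths.

In every part we run three algorithms, one for each reason. For (a) we use Theorem~\ref{thm:robust}, which applies because $k\le\eta\theta$. For (b) we recurse with parameter $\kappa/\sqrt\eta$, which bounds the number of paths that stop there for this reason. For (c) we route one pair, if possible. For each depth and reason, the solutions lie in edge-disjoint parts and can be combined. We return the best combination.

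The function $f$ is subadditive, and $f(k/t)\ge f(k)/t$ for $t\ge1$. So each level of the recursion loses only a factor $O(\log n)$. Each level multiplies the total size of the subproblems by $\tO(1)$, so the running time is polynomial.
\end{proof}

\section{Conclusion and Open Problems}

We have reduced the approximation ratio for planar \EDP\ from $O(\sqrt n)$ to $O(n^{1/4+\epsilon})$, answering the question of~\cite{CKL16}. We do not show that the exponent $1/4$ is optimal. The loss comes from Case~2, where we route at most one pair through each window. To do better, one would have to use the crossings inside the windows as well as those in the rest of the graph. The factor $n^\epsilon$ comes from using a constant number of scales, and we do not know whether it can be made polylogarithmic. Finally, our proof uses planarity throughout, and it gives no new bound for general graphs.

\end{document}
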